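\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Stochastic symmetric hyperbolic systems with bounded and measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
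\maketitle

\noindent\hrulefill
\begin{abstract}
Flandoli, Gubinelli and Priola ({\it Invent. Math.} {\bf 180} (2010) 1--53) showed that Brownian transport noise makes the scalar transport equation well posed. We prove that the same noise regularizes linear symmetric hyperbolic systems whose matrix coefficients are merely bounded and measurable. For almost every Brownian path, weak $L^2_{loc}$-solutions of the conservative system are unique. Under conditions on the divergence they exist, satisfy the energy identity, and keep Sobolev regularity of order at most one up to an arbitrarily small loss. Without noise, uniqueness fails even for divergence free coefficients that lie in $W^{1,q}_{loc}$ for all $q<\infty$. The proof rests on a Schatten class estimate for the covariance operator of the solution. The method also gives uniqueness of $L^\infty$-solutions of the stochastic transport equation with bounded measurable drift and divergence in $L^p$, $p\ge1$, which answers a question of Wei, Lv and Wang.
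\end{abstract}
\noindent\hrulefill

\section{Introduction}

Given $T>0$ and integers $d,n\ge1$, we study the stochastic first order system
\begin{equation}\label{1.1}
\left\{\begin{array}{l}
\partial_tu+\sum_{j=1}^d\partial_j\big(A_j(t,x)u\big)+P(t,x)u+\sum_{j=1}^d\partial_ju\circ\dot B_j(t)=0,\quad (t,x)\in(0,T)\times\R^d,\\[1mm]
u(0,x)=u_0(x),\quad x\in\R^d,
\end{array}\right.
\end{equation}
for an unknown with values in $\mathbb C^n$. Here $B=(B_1,\dots,B_d)$ is a standard Brownian motion on a complete stochastic basis $(\Omega,\mathcal F,\mathbb P,(\mathcal F_t)_{t\ge0})$, and $\circ$ denotes the Stratonovich integral. All components of $u$ are driven by the same $B$. The coefficients are deterministic Borel $n\times n$ matrices, and our standing assumption is
\begin{equation}\label{H}
A_j=A_j^*,\qquad \sum_{j=1}^d\|A_j(t)\|_{L^\infty}+\|P(t)\|_{\cM}\le M\quad\text{for all }t\in[0,T],
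\end{equation}
where
\[
\|P\|_{\cM}=\sup\big\{\|\,|P|f\|_{L^2}:\ \|f\|_{H^1}\le1\big\}.
\]
The class $\cM$ contains $L^\infty$, and $L^q$ when $q>d$ and $q\ge2$. For $d\ge3$ it also contains $L^d$ and $|x|^{-1}$. Since $M$ is arbitrary, a change of time scale covers noise of any nonzero intensity.

Without noise, (\ref{1.1}) is a symmetric hyperbolic system in the sense of Friedrichs \cite{Fri}. Acoustics, the Maxwell equations and the Dirac equation are of this type. The Cauchy problem is well posed for Lipschitz coefficients and, with a loss of derivatives, for log-Lipschitz ones \cite{CDFM}. For $n=1$ much more is true: DiPerna and Lions \cite{DL} proved uniqueness for Sobolev drifts and Ambrosio \cite{Amb} for $BV$ drifts, although it fails for bounded divergence free drifts \cite{Dep}. These proofs rely on renormalization, which is not available for systems. Panov \cite{Pan} recently stressed this obstacle, and proved uniqueness for divergence free systems with locally Lipschitz coefficients of linear growth.

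Noise improves the scalar theory considerably. Flandoli, Gubinelli and Priola \cite{FGP} proved uniqueness of weak $L^\infty$-solutions for bounded H\"older drifts $b$ with $\dv b\in L^p$, $p>2$. Wei, Lv and Wang \cite{WLW} reached a class of Dini continuous drifts, and asked whether bounded measurable $b$ with $\dv b\in L^p$, $p\in[1,\infty)$, is enough. For bounded measurable drifts, Mohammed, Nilssen and Proske \cite{MNP} constructed Sobolev flows; see Luo and Zhao \cite{LZ} for the critical form-bounded case. Maurelli \cite{Mau} obtained uniqueness among solutions adapted to the Brownian filtration. Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} proved Sobolev regularity and path-by-path uniqueness under Ladyzhenskaya--Prodi--Serrin conditions on $b$ and, for the transport equation, on $\dv b$. There are also results for advected vectors and forms \cite{FMN,FO,BT}. In all these works the principal part is one vector field acting on every component, so that the solution moves along a single family of characteristics. When the matrices $A_j$ do not commute there is no such family, and there is no maximum principle. To our knowledge, \textbf{it was not known whether this noise restores uniqueness for such systems, even when the coefficients are H\"older continuous and divergence free.}

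We answer this question for bounded measurable coefficients. Our results are the following.
\begin{itemize}
\item {\it Under (\ref{H}) alone, for almost every Brownian path, (\ref{1.1}) has at most one weak $L^2_{loc}$-solution. If also $\dv A\in L^\infty(0,T;\cM)$, data in $H^s$, $0<s\le1$, give solutions in $H^{s-\eps}$ for every $\eps>0$. If in addition the spatial operator is skew-symmetric, the evolution is unitary on $L^2$ (Theorem \ref{the3.1}).}
\item {\it Without noise, uniqueness fails for an autonomous divergence free $2\times2$ system with coefficients in $W^{1,q}_{loc}$ for all $q<\infty$ (Example \ref{exa3.1}). So the DiPerna--Lions theorem does not extend to systems, while regularization by noise does.}
\item {\it Weak $L^\infty$-solutions of the stochastic transport equation, scalar or symmetric, are unique for bounded measurable coefficients with divergence in $L^p$, for any $p\ge1$ (Theorem \ref{the4.1}). This settles the question of \cite{WLW}.}
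\end{itemize}

In place of the stochastic flow we use the covariance operator $\rho=\E\,V\otimes V$, where $V$ collects the solution and some of its derivatives. It solves a Lindblad equation, in which the noise appears as $\frac12\sum_j[\partial_j,[\partial_j,\rho]]$. The terms that contain derivatives of $A$ are commutators $[\partial_j,F_j]$ with bounded $F_j$. The noise does not dissipate $\tr\rho=\E\|V\|_{L^2}^2$. However, it dissipates $\tr\rho^p$ for every $p>1$, and this dissipation absorbs the commutators. Passing from $\tr\rho^p$ back to $\tr\rho$ costs about $d(p-1)/(2p)$ derivatives, which is as small as we like. A corrector argument then turns the estimate into uniqueness.

Several ingredients come from earlier work. Closed equations for moments of derivatives, and duality as a route to path-by-path uniqueness, are the two main ideas of \cite{BFGM}. Averaged density matrices were used for Schr\"odinger equations with random potentials in \cite{Pil,BS}. The dissipation inequality in Lemma \ref{lem2.1} is the tracial Stroock--Varopoulos inequality \cite{CKMT}. A balance between stretching and Fisher information, similar in spirit to ours, appears in \cite{BBP}. The correctors exploit averaging along Brownian paths, as in \cite{Dav,CG}.

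Section 2 proves the Sobolev estimates for the regularized system. Section 3 treats existence and uniqueness for (\ref{1.1}) and gives examples. Section 4 is devoted to bounded solutions of transport equations, and Section 5 contains concluding remarks.

\medskip\noindent\textbf{Notations.}
The $L^2$ product $\la\cdot,\cdot\ra$ is antilinear in its first argument, and $\|\cdot\|_s$ is the norm of $H^s(\R^d)$. We write $A\cdot\nabla=\sum_jA_j\partial_j$, $\dv A=\sum_j\partial_jA_j$ and $\dv(Au)=\sum_j\partial_j(A_ju)$. Fix $0\le\eta\in C_0^\infty(\{|x|<1\})$ with $\int\eta=1$, and put $\eta_k=k^d\eta(k\,\cdot)$. For a coefficient $G$ we set $G^k=\eta_k*G$, the convolution being in $x$. A tilde denotes the moving frame, $\tilde f(t,x)=f(t,x+B(t))$; on a differential operator it acts on the coefficients. The operator $V\otimes V'$ is $f\mapsto\la V',f\ra V$. The Schatten class $\fS_p$ has norm $\|\rho\|_{\fS_p}=(\tr|\rho|^p)^{1/p}$. Constants $C$ may vary from line to line, but never depend on the approximation parameters $k,K,R$.

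\section{Covariance equations with bounded and measurable coefficients}

Assume (\ref{H}) and put $\cL=A\cdot\nabla+P$ and $\cL^k=A^k\cdot\nabla+P^k$ for $k\ge1$. The norms in (\ref{H}) are translation invariant. Hence, for every $\psi\in L^1(\R^d)$,
\begin{equation}\label{conv}
\|\psi*P\|_{\cM}\le M\|\psi\|_{L^1},\qquad
\|(\psi*A)\cdot\nabla f+(\psi*P)f\|_0\le M\|\psi\|_{L^1}\|f\|_1 .
\end{equation}
By density it follows that $\cL^k(t)f\to\cL(t)f$ in $L^2$ for each $f\in H^1$. We consider the Cauchy problem
\begin{equation}\label{2.1}
\partial_tv+\cL^kv+\sum_{j=1}^d\partial_jv\circ\dot B_j=0,\qquad v(0)=\varphi,
\end{equation}
which in the moving frame reads $\partial_t\tilde v+\tilde\cL^k\tilde v=0$. The coefficients are smooth in $x$, and each of their derivatives is bounded in $(t,x)$. So the classical theory \cite{Fri,BGS} applies to every path. For $\varphi\in H^m$, $m=0,1,\dots$, there is a unique solution $\tilde v\in C([0,T];H^m)$. It is adapted, and the support of $\tilde v(t)$ lies within distance $Mt$ of the support of $\varphi$. The classical bounds grow exponentially with $k$. The next lemma will give bounds that are uniform in $k$.

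\begin{lemma}\label{lem2.1}
Let $D_1,\dots,D_d$ be bounded skew-adjoint operators on a separable Hilbert space. Put $\delta_j\kappa=[D_j,\kappa]$ and $\|\delta\kappa\|_{\fS_2}^2=\sum_j\|\delta_j\kappa\|_{\fS_2}^2$. Let $L(t)$ be a strongly measurable, uniformly bounded family of operators such that
\begin{equation}\label{struct}
\big|\tr\big(\kappa(L+L^*)\kappa\big)\big|\le\Lambda\|\kappa\|_{\fS_2}\big(\|\kappa\|_{\fS_2}+\|\delta\kappa\|_{\fS_2}\big)
\end{equation}
for all $t$ and all self-adjoint $\kappa\in\fS_2$. If $\rho(t)\ge0$ solves
\begin{equation}\label{lind}
\partial_t\rho=-L\rho-\rho L^*+\frac12\sum_j\delta_j^2\rho
\end{equation}
in $\fS_1$, then for $1<p\le2$
\[
\|\rho(t)\|_{\fS_p}\le\exp\Big(\Lambda t+\frac{\Lambda^2t}{2(p-1)}\Big)\|\rho(0)\|_{\fS_p}.
\]
\end{lemma}

\noindent\textbf{Proof.}
The curve $\rho$ is Lipschitz and a.e. differentiable in $\fS_1$. The inequalities of H\"older and Young give
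\[
\tr\rho(t)^p-\tr\rho(r)^p\le p\tr\big(\rho(t)^{p-1}(\rho(t)-\rho(r))\big).
\]
Letting $r\uparrow t$, we get $\frac d{dt}\tr\rho^p\le p\tr(\rho^{p-1}\partial_t\rho)$ for a.e. $t$.

Fix such a $t$ and put $\kappa=\rho^{p/2}$. Take an orthonormal eigenbasis of $\rho$, with eigenvalues $\mu_a$. Then
\begin{align*}
\tr(\rho^{p-1}\delta_j^2\rho)&=-\sum_{a,b}|(D_j)_{ab}|^2(\mu_a^{p-1}-\mu_b^{p-1})(\mu_a-\mu_b)\\
&\le-\frac{4(p-1)}{p^2}\sum_{a,b}|(D_j)_{ab}|^2(\mu_a^{p/2}-\mu_b^{p/2})^2
=-\frac{4(p-1)}{p^2}\|\delta_j\kappa\|_{\fS_2}^2.
\end{align*}
The inequality is the Cauchy--Schwarz inequality for $\int_{\mu_b}^{\mu_a}r^{p/2-1}dr$. Moreover
$\tr(\rho^{p-1}(L\rho+\rho L^*))=\tr(\kappa(L+L^*)\kappa)$. By (\ref{struct}),
\[
\frac1p\frac d{dt}\tr\rho^p\le\Lambda\|\kappa\|_{\fS_2}^2+\Lambda\|\kappa\|_{\fS_2}\|\delta\kappa\|_{\fS_2}-\frac{p-1}2\|\delta\kappa\|_{\fS_2}^2
\le\Big(\Lambda+\frac{\Lambda^2}{2(p-1)}\Big)\tr\rho^p,
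\]
and Gronwall's inequality concludes. $\Box$

\medskip
For an integer $m\ge0$ define
\[
Jf=(c_\alpha\partial^\alpha f)_{|\alpha|\le m},\qquad c_0=1,\qquad c_\alpha=k^{1-|\alpha|}\ \text{ for }\alpha\ne0 .
\]
Thus $Jf=f$ for $m=0$, and $Jf=(f,\nabla f)$ for $m=1$. The main estimate requires no assumption on $\dv A$.

\begin{theorem}\label{the2.1}
Assume (\ref{H}), and let $m\ge0$ and $\eps\in(0,1)$. There is $C=C(d,n,m,\eps,M,T,\eta)$ such that, for all $k\ge1$ and $\varphi\in H^m$, the solution of (\ref{2.1}) satisfies
\begin{equation}\label{main}
\sup_{0\le t\le T}\E\|Jv(t)\|_{-\eps}^2\le C\|J\varphi\|_0^2 .
\end{equation}
\end{theorem}

\noindent\textbf{Proof.}
By density we may take $\varphi\in C_0^\infty$.

\emph{Step 1. The covariance equation.} Let $\Pi$ be the Fourier projection onto $\{|\xi|\le R\}$. Let $\tilde v_R$ solve the ordinary differential equation
\[
\partial_t\tilde v_R+\Pi\tilde\cL^k\tilde v_R=0,\qquad\tilde v_R(0)=\Pi\varphi
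\]
in $\Pi L^2$. This is the usual Friedrichs approximation. For fixed $k$ it is bounded in every Sobolev space, uniformly in $R$ and $\omega$, and $\tilde v_R(t)\to\tilde v(t)$ in $H^m$ as $R\to\infty$.

The space $\cH=J\Pi L^2$ is a closed, translation invariant subspace of vector valued $L^2$. The orthogonal projection $\Gamma$ onto $\cH$ therefore commutes with $\partial_j$, and $D_j=\partial_j|_{\cH}$ is bounded and skew-adjoint. For $f\in\Pi L^2$ put
\[
L(Jf)=J\Pi\cL^kf=\Gamma J\cL^kf .
\]
The process $V=Jv_R=e^{-\sum_jB_jD_j}J\tilde v_R$ solves $dV+LV\,dt+\sum_jD_jV\circ dB_j=0$. By It\^o's formula, $\rho=\E\,V\otimes V$ solves (\ref{lind}). Its initial value has rank one and norm at most $\|J\varphi\|_0^2$.

\emph{Step 2. Verification of (\ref{struct}).} Let $f\in\Pi L^2$ and $V=Jf$. Denote by $\partial^\beta\cL^k$ the operator whose coefficients are $\partial^\beta A^k$ and $\partial^\beta P^k$. By the Leibniz rule,
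\[
c_\alpha\partial^\alpha\cL^kf=\cL^kV_\alpha+\sum_{0\ne\beta\le\alpha}\binom\alpha\beta
k^{1-|\beta|}(\partial^\beta\cL^k)\big(k^{-|\alpha-\beta|}\partial^{\alpha-\beta}f\big).
\]
In each term of the sum choose $l$ with $\beta_l\ge1$. Then
\[
k^{1-|\beta|}\partial^\beta\cL^k=\big[\partial_l,\;k^{1-|\beta|}\partial^{\beta-e_l}\cL^k\big].
\]
By (\ref{conv}), the second entry of this commutator maps $H^1$ to $L^2$ with norm at most $CM$. Also $\|k^{-|\gamma|}\partial^\gamma f\|_1\le C\|V\|_0$ whenever $|\gamma|\le m-1$. Since $\partial_l$ commutes with $J$ and $\partial^\gamma$, we obtain
\[
J\cL^kf=\cL^kV+\sum_l(\partial_lN_l-N_l\partial_l)V,
\]
where $\cL^k$ acts on each block $V_\alpha$, and the operators $N_l:\cH\to L^2$ have norm at most $CM$. Because the $A_l$ are Hermitian,
\[
\cL^k+(\cL^k)^*=-\sum_l[\partial_l,A_l^k]+G,\qquad G=P^k+(P^k)^*.
\]
Hence, on $\cH$,
\begin{equation}\label{comm}
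L+L^*=\sum_l[D_l,F_l]+\Gamma G,\qquad F_l=\Gamma N_l+(\Gamma N_l)^*-\Gamma A_l^k,\qquad\|F_l\|\le CM .
\end{equation}

Let $\kappa$ be a self-adjoint Hilbert--Schmidt operator on $\cH$. By cyclicity of the trace,
\[
|\tr(\kappa[D_l,F_l]\kappa)|=\big|\tr\big(F_l((\delta_l\kappa)\kappa+\kappa\,\delta_l\kappa)\big)\big|\le CM\|\kappa\|_{\fS_2}\|\delta_l\kappa\|_{\fS_2}.
\]
For the last term of (\ref{comm}), extend $\kappa$ by zero to $L^2$ and let $\kappa(x,y)$ be its kernel. The kernel of $\delta_l\kappa$ is $(\partial_{x_l}+\partial_{y_l})\kappa$. As $\|G\|_{\cM}\le2M$,
\begin{align*}
\|G\kappa\|_{\fS_2}^2=\iint|G(x)\kappa(x,x+h)|^2dx\,dh&\le4M^2\int\|\kappa(\cdot,\cdot+h)\|_1^2\,dh\\
&=4M^2\big(\|\kappa\|_{\fS_2}^2+\|\delta\kappa\|_{\fS_2}^2\big).
\end{align*}
So (\ref{struct}) holds with $\Lambda=CM$, independently of $k$ and $R$.

\emph{Step 3. A local estimate.} Choose $p\in(1,2]$ such that $q=2p/(p-1)>d/\eps$. We use the Kato--Seiler--Simon inequality \cite[Theorem 4.1]{Sim}: on $L^2(\R^d)$,
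\[
\|f(x)g(-i\nabla)\|_{\fS_q}\le(2\pi)^{-d/q}\|f\|_{L^q}\|g\|_{L^q},\qquad2\le q<\infty .
\]
If $\chi$ is the indicator of a ball, it shows that $W=(1-\Delta)^{-\eps/2}\chi$ belongs to $\fS_q$, with a bound independent of the center. By H\"older's inequality and Lemma \ref{lem2.1},
\[
\E\|\chi Jv_R(t)\|_{-\eps}^2=\tr(W\rho(t)W^*)\le\|W\|_{\fS_q}^2\|\rho(t)\|_{\fS_p}\le C\|J\varphi\|_0^2 .
\]
Letting $R\to\infty$, we conclude that
\begin{equation}\label{loc}
\E\|\chi Jv(t)\|_{-\eps}^2\le C\|J\varphi\|_0^2,
\end{equation}
where $C$ depends on the radius of the ball but not on its center.

\emph{Step 4. Removal of the cut-off.} Suppose first that $\varphi$ is supported in a cube of side $2$. For $z\in\mathbb Z^d$ let $\Omega_z=\{B(t)\in z+[0,1)^d\}$. By finite speed of propagation, $Jv(t)=\chi_zJv(t)$ on $\Omega_z$, where $\chi_z$ is the indicator of a deterministic ball whose radius depends only on $d,M,T$. Put $\lambda=z/|z|$, with $\lambda=0$ if $z=0$. Then
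\[
1_{\Omega_z}\le Ce^{-|z|}\,e^{\lambda\cdot B(t)-|\lambda|^2t/2}.
\]
Under the measure with density $e^{\lambda\cdot B(t)-|\lambda|^2t/2}$, the process $B(r)-\lambda r$, $r\le t$, is a Brownian motion. The function $v$ solves (\ref{2.1}) driven by this process, with $A_j+\lambda_jI$ in place of $A_j$. These coefficients satisfy (\ref{H}) with the constant $M+d$. So (\ref{loc}) gives
\[
\E\big[1_{\Omega_z}\|Jv(t)\|_{-\eps}^2\big]\le Ce^{-|z|}\|J\varphi\|_0^2,
\]
and summing over $z$ proves (\ref{main}) in this case.

In general, take a smooth partition of unity $\zeta(\cdot-z)$, $z\in\mathbb Z^d$, with $\zeta$ supported in $(-1,1)^d$. Let $v_z$ be the solution with datum $\varphi_z=\zeta(\cdot-z)\varphi$. Since $c_\alpha\le c_\gamma$ for $\gamma\le\alpha$, we have $\sum_z\|J\varphi_z\|_0^2\le C\|J\varphi\|_0^2$. Each $v_z(t)$ is supported in a ball of fixed radius around $z+B(t)$. Let $\zeta_z$ be translates of one smooth cut-off, equal to $1$ on these balls. The bound $\sum_z\|\zeta_z\psi\|_\eps^2\le C\|\psi\|_\eps^2$ is clear for $\eps=0,1$ and follows in between by interpolation. By duality,
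\[
\|Jv(t)\|_{-\eps}^2\le C\sum_z\|Jv_z(t)\|_{-\eps}^2 .
\]
Taking expectations gives (\ref{main}). $\Box$

\begin{corollary}\label{cor2.1}
Assume (\ref{H}) and let $\eps\in(0,1)$. Uniformly in $k\ge1$ and $t\in[0,T]$,
\begin{gather}
\E\|v(t)\|_{s-\eps}^2\le C\|\varphi\|_s^2,\qquad0\le s\le1,\label{sob}\\
\E\|v(t)\|_1^2+k^{-2}\,\E\|v(t)\|_2^2\le Ck^{2\eps}\|\varphi\|_3^2 .\label{high}
\end{gather}
\end{corollary}

\noindent\textbf{Proof.}
The cases $m=0,1$ of Theorem \ref{the2.1} are (\ref{sob}) for $s=0,1$. The other values of $s$ follow by interpolation. For (\ref{high}) take $m=3$. With $\la\xi\ra=(1+|\xi|^2)^{1/2}$, we have $\|J\varphi\|_0\le C\|\varphi\|_3$ and
\[
\la\xi\ra^2+k^{-2}\la\xi\ra^4\le Ck^{2\eps}\la\xi\ra^{2-2\eps}(1+k^{-4}|\xi|^4)\le Ck^{2\eps}\la\xi\ra^{-2\eps}\sum_{|\alpha|\le3}c_\alpha^2|\xi^\alpha|^2.\qquad\Box
\]

\section{Stochastic symmetric systems with bounded and measurable coefficients}

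In the moving frame, (\ref{1.1}) becomes $\partial_t\tilde u+\dv(\tilde A\tilde u)+\tilde P\tilde u=0$. This makes sense for each continuous path.

\begin{definition}\label{def3.1}
Fix $\omega\in\Omega$ and $u_0\in L^2_{loc}(\R^d)$. A function $u\in L^2_{loc}([0,T]\times\R^d)$ is a weak solution of (\ref{1.1}) at $\omega$ if
\begin{equation}\label{weak}
\la u_0,\phi(0)\ra+\int_0^T\la\tilde u,\partial_t\phi+\tilde A\cdot\nabla\phi-\tilde P^*\phi\ra\,dt=0
\quad\text{for all }\phi\in C_0^\infty([0,T)\times\R^d).
\end{equation}
\end{definition}

Since $\partial_t\tilde u\in L^2(0,T;H^{-1}_{loc})$, we always take the version of $u$ that is continuous in time with values in distributions. For adapted $u$, the It\^o--Wentzell formula applied to mollifications of $u$ shows that (\ref{weak}) is equivalent to the Stratonovich formulation, exactly as for $n=1$ \cite{FGP,BFGM}. The definition itself requires no measurability in $\omega$.

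Let $u^k$ denote the solution of (\ref{1.1}) with coefficients $A^k$ and $P^k$. Our main theorem is the following.

\begin{theorem}\label{the3.1}
Assume (\ref{H}).

(i) \textbf{(Uniqueness)} There is an event $\Omega_0$ of probability one such that, for every $\omega\in\Omega_0$ and every $u_0\in L^2_{loc}$, (\ref{1.1}) has at most one weak solution at $\omega$.

(ii) \textbf{(Existence and regularity)} Assume also that $\|\dv A(t)\|_{\cM}\le M$ for all $t$, and let $u_0\in H^s$ with $0<s\le1$. Then the weak solution $u$ exists almost surely and is adapted. For every $\eps\in(0,s)$,
\begin{equation}\label{reg}
\sup_{0\le t\le T}\E\|u(t)\|_{s-\eps}^2\le C(d,n,s,\eps,M,T)\|u_0\|_s^2 .
\end{equation}
Moreover $u^k\to u$ in $L^2_{loc}([0,T]\times\R^d)$ in probability.

(iii) \textbf{(Energy identity)} Assume in addition that $\Sigma=\dv A+P+P^*$ is bounded. Then almost surely the following holds for all $u_0\in L^2$ at once. The weak solution exists and belongs to $C([0,T];L^2)$. For every $t\in[0,T]$, $u^k(t)\to u(t)$ in $L^2$ and
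\begin{equation}\label{energy}
\|u(t)\|_0^2=\|u_0\|_0^2-\int_0^t\la u,\Sigma u\ra\,dr .
\end{equation}
The operators $U(t):u_0\mapsto u(t)$ are bounded and invertible on $L^2$, and they are unitary if $\Sigma=0$.
\end{theorem}

Uniqueness by duality would be immediate if the adjoint equation had $H^1$ solutions. Corollary \ref{cor2.1} misses this by $\eps$ derivatives. The next lemma closes the gap by using the noise a second time.

\begin{lemma}\label{lem3.1}
Assume (\ref{H}) and let $\varphi\in C_0^\infty(\R^d)$. For $k=2,4,8,\dots$ there are random functions $\phi^k\in H^1((0,T)\times\R^d)$, vanishing for $x$ outside a fixed ball, such that $\phi^k(0)=\varphi$ and
\[
\E\int_0^T\|\partial_t\phi^k+\tilde\cL\phi^k\|_0^2\,dt\le C(\varphi)\,k^{-1/8}.
\]
\end{lemma}

\noindent\textbf{Proof.}
Write $\|f\|_{\Omega,s}=(\E\|f\|_s^2)^{1/2}$. In this proof $v$ denotes the solution in the moving frame: $\partial_tv+\tilde\cL^kv=0$ and $v(0)=\varphi$. By (\ref{conv}), for all $K\ge1$,
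\begin{equation}\label{LK}
\|\tilde\cL^Kf\|_0\le C\|f\|_1,\qquad\|\tilde\cL^Kf\|_1\le C(K\|f\|_1+\|f\|_2).
\end{equation}
Combining this with (\ref{high}) for $\eps=1/16$, we get
\begin{equation}\label{vk}
\|v(t)\|_{\Omega,1}\le Ck^{1/16},\qquad\|v(t)\|_{\Omega,2}+\|\partial_tv(t)\|_{\Omega,1}\le Ck^{17/16}.
\end{equation}
The error $(\tilde\cL-\tilde\cL^k)v$ need not be small, but it oscillates rapidly in time. We remove it one dyadic scale at a time.

For dyadic $K\ge k$ put $\cE_K=\tilde\cL^{2K}-\tilde\cL^K$. Divide $[0,T]$ into $\lceil K^{3/2}\rceil$ intervals of equal length $\tau$, so that $\tau$ is comparable to $K^{-3/2}$. For $t$ in one such interval $[a,a+\tau)$ define
\begin{gather*}
v_K(t)=v(a),\qquad y_K(t)=\frac1\tau\int_a^{a+\tau}\cE_K(r)v(a)\,dr,\\
\theta_K(t)=-\int_a^t\big(\cE_K(r)v(a)-y_K(r)\big)dr .
\end{gather*}
The function $\theta_K$ vanishes at all the division points, so it belongs to $H^1((0,T)\times\R^d)$. By dominated convergence we can choose a dyadic $K_1>k$ with
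\[
\E\int_0^T\|(\tilde\cL-\tilde\cL^{K_1})v\|_0^2\,dt\le k^{-1}.
\]
Set $\phi^k=v+\sum_{k\le K<K_1}\theta_K$. Then $\phi^k(0)=\varphi$, and $\phi^k(t)$ is supported within distance $MT$ of the support of $\varphi$. Moreover
\begin{equation}\label{err}
\partial_t\phi^k+\tilde\cL\phi^k=(\tilde\cL-\tilde\cL^{K_1})v+\sum_{k\le K<K_1}\big(\cE_K(v-v_K)+\tilde\cL\theta_K+y_K\big).
\end{equation}
From (\ref{LK}) and (\ref{vk}),
\begin{equation}\label{err1}
\|\cE_K(v-v_K)\|_{\Omega,0}+\|\tilde\cL\theta_K\|_{\Omega,0}\le C\tau\big(k^{17/16}+Kk^{1/16}\big)\le CK^{-1/2}k^{1/16}.
\end{equation}

It remains to estimate $y_K$. Let $p_r$ be the density of $B(r)$, and let $\psi_K=\eta_{2K}-\eta_K$. Since $\int\psi_K=0$ and $\int|x||\psi_K|\le2/K$,
\[
\|p_r*\psi_K\|_{L^1}\le\frac2K\|\nabla p_r\|_{L^1}\le\frac C{K\sqrt r}.
\]
Let $a\le r<r'$. Conditioning $\cE_K(r')$ on $\mathcal F_r$ gives the operator whose coefficients are $p_{r'-r}*\psi_K*A(r')$ and $p_{r'-r}*\psi_K*P(r')$, translated by $B(r)$. Both $v(a)$ and $\cE_K(r)v(a)$ are $\mathcal F_r$-measurable. So (\ref{conv}) yields
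\[
\big|\E\la\cE_K(r)v(a),\cE_K(r')v(a)\ra\big|\le\frac C{K\sqrt{r'-r}}\,\|v(a)\|_{\Omega,1}^2 .
\]
Integrating in $r$ and $r'$, we obtain
\begin{equation}\label{err2}
\|y_K\|_{\Omega,0}^2\le\frac{Ck^{1/8}}{K\sqrt\tau}\le Ck^{1/8}K^{-1/4}.
\end{equation}
By (\ref{err1}) and (\ref{err2}), the sum in (\ref{err}) has norm $\|\cdot\|_{\Omega,0}$ at most $Ck^{-1/16}$. $\Box$

\medskip\noindent\textbf{Proof of Theorem \ref{the3.1}.}
(i) Fix $t_0\in(0,T)$ and $\varphi\in C_0^\infty$. Apply Lemma \ref{lem3.1} on $[0,t_0]$ to the Brownian motion $B(t_0-r)-B(t_0)$, with its own filtration, and to the coefficients $-A(t_0-r)$ and $P(t_0-r)^*$. Call the resulting functions $\hat\phi^k$, and put $\phi^k(t,x)=\hat\phi^k(t_0-t,x+B(t_0))$. Then $\phi^k(t_0)=\varphi(\cdot+B(t_0))$, and the functions
\[
e^k=\partial_t\phi^k+\tilde A\cdot\nabla\phi^k-\tilde P^*\phi^k
\]
satisfy $\sum_k\E\int_0^{t_0}\|e^k\|_0^2\,dt<\infty$, the sum being over dyadic $k$. So almost surely $e^k\to0$ in $L^2((0,t_0)\times\R^d)$. Let $\Omega_0$ be the event that this holds for all rational $t_0$ and all $\varphi$ in a countable dense subset of $C_0^\infty$.

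Let $\omega\in\Omega_0$, and let $u$ be a weak solution at $\omega$ with $u_0=0$. For smooth $\phi$ with bounded support, (\ref{weak}) gives
\[
\la\tilde u(t_0),\phi(t_0)\ra=\int_0^{t_0}\la\tilde u,\partial_t\phi+\tilde A\cdot\nabla\phi-\tilde P^*\phi\ra\,dt .
\]
The right side is continuous for the $H^1((0,t_0)\times\R^d)$ norm on functions supported in a fixed ball. We can approximate $\phi^k$ in this norm by smooth functions with the same value at $t_0$. Hence
\[
\la u(t_0),\varphi\ra=\int_0^{t_0}\la\tilde u,e^k\ra\,dt .
\]
The $e^k$ are supported in one ball, so the right side tends to zero. Thus $u(t_0)=0$ for all rational $t_0$, and $u=0$ by continuity. By linearity this proves (i).

(ii) The function $u^k$ solves (\ref{2.1}) with $P+\dv A$ in place of $P$. So it satisfies (\ref{reg}) uniformly in $k$, by (\ref{sob}). Put $X_k=\|u^k\|_{L^2(0,T;H^{s-\eps})}$. Then $\sup_k\E X_k^2<\infty$, and $\liminf_kX_k<\infty$ almost surely by Fatou's lemma. The conservative form of the equation gives $\|\partial_t\tilde u^k\|_{-1}\le C\|u^k\|_0$.

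Fix $\omega\in\Omega_0$ and a subsequence along which $X_k$ is bounded. By the Aubin--Lions and Arzel\`a--Ascoli theorems, $\tilde u^k$ is relatively compact along it in
\[
\mathcal X=L^2_{loc}([0,T]\times\R^d)\cap C([0,T];H^{-2}_{loc}).
\]
Every limit point satisfies (\ref{weak}), because $\tilde A^k\cdot\nabla\phi-(\tilde P^k)^*\phi$ converges strongly in $L^2$. So a weak solution $u$ exists almost surely, and by (i) every such subsequence converges to $\tilde u$. The subsequence defined by $X_k\le1+\liminf_lX_l$ is chosen measurably, so $u$ is measurable.

We have shown that $1_{\{X_k\le N\}}\operatorname{dist}_{\mathcal X}(\tilde u^k,\tilde u)\to0$ almost surely, for each $N$. Since $\sup_k\mathbb P(X_k>N)\le C/N^2$, we get $\tilde u^k\to\tilde u$ in $\mathcal X$ in probability. Hence $u$ is adapted, and (\ref{reg}) follows from Fatou's lemma along an almost surely convergent subsequence.

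(iii) Extend the coefficients by zero to $[0,T+1]$, and use (i) and (ii) on this interval. Put $\mu=\frac12\|\Sigma\|_{L^\infty}$. Each $u^k$ satisfies (\ref{energy}) with $\Sigma^k$ in place of $\Sigma$, so
\begin{equation}\label{two}
e^{-\mu t}\|u_0\|_0\le\|u^k(t)\|_0\le e^{\mu t}\|u_0\|_0 .
\end{equation}
Let $\omega\in\Omega_0$ and $u_0\in L^2$. The functions $\tilde u^k$ are equi-Lipschitz in $H^{-1}$. By weak compactness and (i), $u^k(t)\rightharpoonup u(t)$ in $L^2$ for every $t$, where $u$ is the weak solution, and $u$ is weakly continuous. The same construction can be started at any time $r$ from the datum $u(r)$. It gives $u$ again: the difference, extended by zero to $[0,r]$, is a weak solution with zero datum. Therefore
\begin{equation}\label{mono}
\|u(t)\|_0\le e^{\mu(t-r)}\|u(r)\|_0\qquad\text{for }r\le t .
\end{equation}

Now let $u_0$ belong to a countable subset of $C_0^\infty$ that is dense in $L^2$. By (ii) and finite speed of propagation, almost surely a subsequence of $u^k$ converges to $u$ in $L^2((0,T+1)\times\R^d)$. Along it, $\|u^k(t)\|_0^2$ converges for every $t$ to the right side of (\ref{energy}), which we call $e(t)$. So $\|u(t)\|_0^2\le e(t)$ for all $t$, with equality for a.e. $t$. Letting $t\downarrow r$ in (\ref{mono}) through times of equality gives $e(r)\le\|u(r)\|_0^2$ for every $r\le T$. This proves (\ref{energy}) for these data, and by density for all $u_0\in L^2$. As $u$ is weakly continuous and its norm is continuous, $u\in C([0,T];L^2)$.

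Put $w^k=u^k-u$. Subtract the two energy identities, and use $w^k(t)\rightharpoonup0$ and $\Sigma^ku\to\Sigma u$ in $L^2$. This gives
\[
\|w^k(t)\|_0^2=-\int_0^t\la w^k,\Sigma^kw^k\ra\,dr+o(1).
\]
Gronwall's inequality, applied to $\limsup_k\|w^k(t)\|_0^2$, shows that $w^k(t)\to0$ in $L^2$. In particular $U(t)$ inherits both bounds in (\ref{two}).

Finally, let $g\in L^2$, and solve the regularized system with the value $g$ at time $t$. These solutions are bounded in $L^\infty(0,T;L^2)$ by (\ref{two}). A weak limit point is a weak solution, with some datum $f\in L^2$, that takes the value $g$ at time $t$. By (i), $U(t)f=g$. So $U(t)$ is invertible, and by (\ref{energy}) it is unitary when $\Sigma=0$. $\Box$

\begin{remark}\label{rem3.1}\rm
When $\Sigma=0$ there is no anomalous dissipation. Add a viscosity $\nu\Delta u$, and take solutions $u^\nu$ satisfying
$\|u^\nu(t)\|_0^2+2\nu\int_0^t\|\nabla u^\nu\|_0^2\,dr\le\|u_0\|_0^2$.
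By (i) they converge weakly to $u$, whose norm is $\|u_0\|_0$. So the convergence is strong and $\nu\int_0^T\|\nabla u^\nu\|_0^2\,dr\to0$, almost surely.
\end{remark}

The next example shows that the noise cannot be dropped, even for coefficients far more regular than those of Theorem \ref{the3.1}.

\begin{example}\label{exa3.1}\rm
Let $d=n=2$ and use polar coordinates $(r,\vartheta)$. Let $h$ be smooth and positive on $(0,\infty)$, with $h(r)=r^2\log^2r$ for $r\le1/2$ and $h(r)=1$ for $r\ge1$. Put
\[
\psi=h(r)e^{2i\vartheta},\qquad\beta=(-\partial_2\psi,\partial_1\psi),\qquad
A_j=\begin{pmatrix}0&\bar\beta_j\\ \beta_j&0\end{pmatrix},\qquad P=0 .
\]
The $A_j$ are bounded and Hermitian, and $\dv A=0$. Near the origin $|A|\le Cr\log^2r$ and $|\nabla A|\le C\log^2r$. So $A\in W^{1,q}_{loc}$ for every $q<\infty$.

The function $\tau(r)=\int_0^rs\,ds/(2h(s))$ is finite and maps $(0,\infty)$ onto itself. From $\beta\cdot\nabla f=r^{-1}(\psi_rf_\vartheta-\psi_\vartheta f_r)$ we find
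\begin{align*}
\beta\cdot\nabla\big(e^{-i\vartheta}h^{-1/2}F(\tau)\big)&=-ie^{i\vartheta}h^{-1/2}F'(\tau),\\
\bar\beta\cdot\nabla\big(e^{i\vartheta}h^{-1/2}F(\tau)\big)&=ie^{-i\vartheta}h^{-1/2}F'(\tau).
\end{align*}
Hence, for any real $g\in C_0^\infty(0,T)$,
\[
u(t,x)=h(r)^{-1/2}\,g(t-\tau(r))\,\big(e^{-i\vartheta},\,-ie^{i\vartheta}\big)
\]
solves $\partial_tu+\dv(Au)=0$ for $x\ne0$, and $\|u(t)\|_0^2=8\pi\int_0^tg^2$. Cutting a test function off in $\{r\le\eps\}$ produces an error of order at most
\[
\eps^{-1}\int_{r\le\eps}|A||u|\,dx\le C\eps\log^2\eps\,\|u(t)\|_0\longrightarrow0 .
\]
So $u$ is a weak solution on all of $\R^2$, and there are infinitely many such solutions with $u_0=0$. Separating real and imaginary parts gives a real symmetric $4\times4$ example in the setting of \cite{Pan}. With noise, the same coefficients generate a unique unitary evolution, by Theorem \ref{the3.1}.
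\end{example}

\begin{example}\label{exa3.2}\rm
Let $d=3$, $n=4$, and let $\alpha_0,\dots,\alpha_3$ be the Dirac matrices. The Dirac equation for a point nucleus of charge $Z$ moving along a Brownian path is
\[
i\partial_t\Psi=\Big(-i\sum_{j=1}^3\alpha_j\partial_j+\alpha_0-\frac Z{|x+B(t)|}\Big)\Psi .
\]
This is (\ref{1.1}) in the moving frame, with $A_j=\alpha_j$ and $P=i(\alpha_0-Z/|x|)$. Hardy's inequality gives $P\in\cM$, and $\Sigma=0$. So for every $Z\in\R$, almost surely, each $L^2$ datum has exactly one weak solution, and the evolution is unitary. For a nucleus at rest and $|Z|>\sqrt3/2$, the Hamiltonian on $C_0^\infty(\R^3)$ has more than one self-adjoint extension \cite{Tha}, and different extensions give different weak solutions.
\end{example}

\section{Stochastic transport equations}

We turn to bounded solutions of
\begin{equation}\label{4.1}
\partial_tu+A\cdot\nabla u+\sum_{j=1}^d\partial_ju\circ\dot B_j=0,\qquad u(0)=u_0\in L^\infty(\R^d).
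\end{equation}
For $n=1$ and $A=b$ this is the equation of \cite{FGP,WLW}. Theorem \ref{the3.1}(i), with $P=-\dv A$, covers it when $\dv A\in L^\infty(0,T;\cM)$. We now allow a divergence that is only integrable. The following is the usual notion of solution, written in It\^o form \cite{FGP}.

\begin{definition}\label{def4.1}
Let $A$ be bounded, with $\dv A\in L^1_{loc}([0,T]\times\R^d)$. A bounded, $(\mathcal F_t)$-progressively measurable field $u$ is a weak $L^\infty$-solution of (\ref{4.1}) if, for every $\varphi\in C_0^\infty$ and $t\in[0,T]$, almost surely
\[
\la\varphi,u(t)\ra=\la\varphi,u_0\ra+\int_0^t\big\la\dv(A\varphi)+\tfrac12\Delta\varphi,u\big\ra\,dr+\sum_j\int_0^t\la\partial_j\varphi,u\ra\,dB_j .
\]
\end{definition}

The filtration may be larger than that of $B$.

\begin{theorem}\label{the4.1}
Let the $A_j$ be bounded, measurable and Hermitian. Suppose that
\[
(1+|x|)^{-\nu}\dv A\in L^1((0,T)\times\R^d)\quad\text{for some }\nu\ge0,
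\]
which holds if $\dv A\in L^p((0,T)\times\R^d)$ for some $p\in[1,\infty]$. Then any two weak $L^\infty$-solutions of (\ref{4.1}) with the same datum coincide almost surely. For $n=1$, every $u_0\in L^\infty$ has exactly one weak $L^\infty$-solution.
\end{theorem}

\noindent\textbf{Proof.}
For $n=1$, a weak $L^\infty$-solution exists whenever $b$ and $\dv b$ are locally integrable \cite[Section 4]{FGP}. For uniqueness let $u_0=0$ and $|u|\le1$. We carry out the case $p=2$ of the argument of Section 2 directly on the weak solution.

\emph{Step 1. The covariance equation.} We may assume $\nu>d$. Put $w=(1+|x|^2)^{-\nu/2}$, $\ell=\nabla\log w$ and $z=wu$. The field $\ell$ and its gradient are bounded, and
\begin{gather*}
dz=\Big(Y+\frac12\sum_j(\partial_j-\ell_j)^2z\Big)dt-\sum_j(\partial_j-\ell_j)z\,dB_j,\\
Y=-\dv(Az)+(\dv A)z+(\ell\cdot A)z .
\end{gather*}
Let $Q(t,x,y)=\E\,z(t,x)z(t,y)^*$, $\delta_j=\partial_{x_j}+\partial_{y_j}$ and $\lambda_j=\ell_j(x)+\ell_j(y)$. Apply It\^o's product rule to two test functions and take expectations. In the sense of distributions,
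\begin{equation}\label{Q}
\partial_tQ=\frac12\sum_j(\delta_j-\lambda_j)^2Q+\E\big[Y(x)z(y)^*+z(x)Y(y)^*\big],\qquad Q(0)=0 .
\end{equation}

For $R\ge1$ define
\[
f=(1-R^{-2}\Delta)^{-1}z,\qquad V=\cT z=(f,R^{-1}\nabla f)=(V_0,V_1,\dots,V_d).
\]
The operator $\cT$ is a contraction on $L^2$, it maps $L^2$ to $H^1$, and $\cT^*\cT z=f$. It is the convolution with $R^dg(R\,\cdot)$, where $g$ is integrable, decays exponentially and has integral $(1,0,\dots,0)$. Hence $|V|\le Cw$, and $\cT\phi\to(\phi,0)$ in $L^1$ or $L^2$ as $R\to\infty$ whenever $\phi$ lies in that space.

Let $\rho=\E\,V\otimes V$, and let $Q_R$ be its kernel. Then $|Q_R|\le Cw(x)w(y)$ and $\delta_jQ_R\in L^\infty(0,T;L^2)$. Put
\[
q(t)=\|Q(t)\|_{L^2}\ge\|\rho(t)\|_{\fS_2},\qquad\sigma(t)=\|\delta\rho(t)\|_{\fS_2}.
\]
Apply $\cT$ to (\ref{Q}) in both variables. The result has the form $\partial_tQ_R=\sum_j\delta_jg_j+h_1+h_2$, with $g_j,h_2\in L^2$ and $h_1\in L^1$ on $(0,T)\times\R^{2d}$. Since $Q_R$ is bounded and $Q_R,\delta_jQ_R\in L^2$, mollification in $(x,y)$ justifies testing this equation with $Q_R$. We obtain
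\begin{equation}\label{id}
\frac12\|\rho(t)\|_{\fS_2}^2=\int_0^t(I_0+I_1+I_2+I_3)\,dr,
\end{equation}
where $I_0$ comes from the first sum in (\ref{Q}), and $I_1,I_2,I_3$ come from the three terms of $Y$, in order.

\emph{Step 2. The terms $I_0$, $I_2$ and $I_3$.} We have
\[
(\delta_j-\lambda_j)^2Q=\delta_j^2Q-2\delta_j(\lambda_jQ)+(\delta_j\lambda_j+\lambda_j^2)Q,
\]
and $\cT$ commutes with derivatives. Therefore
\[
I_0\le-\tfrac12\sigma^2+Cq(q+\sigma),\qquad I_3\le Cq^2 .
\]
Because $w\dv A\in L^1$, both $\cT((\dv A)z)$ and $(\dv A)V$ converge to $((\dv A)z,0)$ in $L^1(\Omega\times(0,T)\times\R^d)$. So, up to an error that tends to zero in $L^1(0,T)$ as $R\to\infty$,
\[
I_2=2\iint\tr\big(Q_R^*\dv A(x)\,Q_R\big)dx\,dy
=-4\operatorname{Re}\sum_j\iint\tr\big((\delta_jQ_R)^*A_j(x)Q_R\big)dx\,dy\le Cq\sigma .
\]
Here $A_j$ acts on each block, and the integration by parts is justified by mollifying $A$.

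\emph{Step 3. The term $I_1$.} Let primes denote an independent copy of $z$ and of the quantities built from it. Put $Z=-\cT\dv(Az)\in L^2$. Exchanging the two copies in one of the two terms, we get
\[
I_1=\tr\big(\rho\,\E[Z\otimes V+V\otimes Z]\big)=\E\big[(\la V',Z\ra+\la Z',V\ra)\la V,V'\ra\big].
\]
We have $z'=V_0'-R^{-1}\sum_l\partial_lV_l'$ and $A\cdot\nabla f=R\sum_jA_jV_j$, and $\partial_jV_l=\partial_lV_j$ for $j,l\ge1$. Therefore
\[
\la Z',V\ra=\la z',A\cdot\nabla f\ra=\sum_j\la V',A_j\partial_jV\ra-\sum_{j,l}\big(\la\partial_lV_l',A_jV_j\ra+\la V_l',A_j\partial_lV_j\ra\big).
\]
Let $N_lV$ be the vector whose $l$-th block is $\sum_jA_jV_j$ and whose other blocks vanish. Put $F_l=A_l-N_l-N_l^*$, which is a bounded matrix function. Add to the last identity its complex conjugate with the two copies exchanged. This gives
\[
\la V',Z\ra+\la Z',V\ra=\sum_l\big(\la\partial_lV',F_lV\ra+\la V',F_l\partial_lV\ra\big).
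\]
Put $\rho_l=\E\,\partial_lV\otimes V$. Then $\delta_l\rho=\rho_l+\rho_l^*$, and $\rho_l^*\rho+\rho\rho_l=0$ because $\partial_l$ is skew-symmetric. Hence
\[
I_1=\sum_l\tr\big(F_l(\rho_l\rho+\rho\rho_l^*)\big)=\sum_l\tr\big(F_l((\delta_l\rho)\rho+\rho\,\delta_l\rho)\big)\le Cq\sigma .
\]

\emph{Step 4. Conclusion.} Inserting these bounds in (\ref{id}) and absorbing $\sigma$, we find
\[
\|\rho(t)\|_{\fS_2}^2\le C\int_0^tq^2\,dr+o(1),
\]
with $C$ independent of $R$. As $R\to\infty$ the left side tends to $q(t)^2$. By Gronwall's inequality $Q=0$. So $\E|\la\varphi,z(t)\ra|^2=0$ for all $\varphi$ and $t$, and $u=0$. $\Box$

\begin{remark}\label{rem4.1}\rm
Theorem \ref{the4.1} applies to Depauw's bounded divergence free field \cite{Dep}, for which the deterministic equation has several bounded solutions. Its conclusion is pathwise uniqueness, that is, uniqueness among adapted solutions. Theorem \ref{the3.1}(i) gives the stronger path-by-path uniqueness, under a stronger condition on the divergence.
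\end{remark}

\section{Conclusions}

We have shown that regularization by Brownian transport noise does not depend on the existence of characteristics. It holds for symmetric hyperbolic systems with bounded measurable coefficients, although without noise such systems can be ill posed even for Sobolev coefficients. The mechanism is contained in (\ref{comm}) and Lemma \ref{lem2.1}. The uncontrolled part of the generator is a commutator with the generators of the noise, and such commutators are absorbed in every Schatten class $\fS_p$ with $1<p\le2$.

Two of the structural assumptions cannot simply be dropped. If the coefficients may depend on the noise, then $A(x-B(t))$, with $A$ from Example \ref{exa3.1}, brings back non-uniqueness. If symmetry is weakened to strict hyperbolicity, then the ill posed wave equations of \cite{CDS} remain ill posed, because their coefficients depend only on $t$ and the noise merely translates their solutions.

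Several questions remain open. The constant in Lemma \ref{lem2.1} blows up as $p\downarrow1$, and we do not know whether the loss of $\eps$ derivatives in (\ref{reg}) is necessary for systems. We have not treated unbounded principal coefficients in the Ladyzhenskaya--Prodi--Serrin class, which are admissible for $n=1$ \cite{BFGM}. Finally, our uniqueness theorem for (\ref{1.1}) and our a priori estimates need no condition on $\dv A$, but our existence theorem does.

\begin{thebibliography}{99}\small
\bibitem{Amb} L. Ambrosio, Transport equation and Cauchy problem for $BV$ vector fields, Invent. Math. 158 (2004) 227--260.
\bibitem{BS} M. Beceanu, A. Soffer, A semilinear Schr\"odinger equation with random potential, arXiv:1903.03451.
\bibitem{BFGM} L. Beck, F. Flandoli, M. Gubinelli, M. Maurelli, Stochastic ODEs and stochastic linear PDEs with critical drift: regularity, duality and uniqueness, Electron. J. Probab. 24 (2019), no. 136.
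\bibitem{BBP} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations, Invent. Math. 227 (2022) 429--516.
\bibitem{BGS} S. Benzoni-Gavage, D. Serre, Multidimensional Hyperbolic Partial Differential Equations, Oxford University Press, 2007.
\bibitem{BT} A. Bethencourt-de-Le\'on, S. Takao, Transport noise restores uniqueness and prevents blow-up in geometric transport equations, arXiv:2211.14695.
\bibitem{CG} R. Catellier, M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, Stochastic Process. Appl. 126 (2016) 2323--2366.
\bibitem{CDS} F. Colombini, E. De Giorgi, S. Spagnolo, Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps, Ann. Scuola Norm. Sup. Pisa 6 (1979) 511--559.
\bibitem{CDFM} F. Colombini, D. Del Santo, F. Fanelli, G. M\'etivier, On the Cauchy problem for microlocally symmetrizable hyperbolic systems with log-Lipschitz coefficients, arXiv:1610.03884.
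\bibitem{CKMT} T. Cubitt, M. Kastoryano, A. Montanaro, K. Temme, Quantum reverse hypercontractivity, J. Math. Phys. 56 (2015) 102204.
\bibitem{Dav} A. M. Davie, Uniqueness of solutions of stochastic differential equations, Int. Math. Res. Not. (2007), rnm124.
\bibitem{Dep} N. Depauw, Non unicit\'e des solutions born\'ees pour un champ de vecteurs $BV$ en dehors d'un hyperplan, C. R. Math. Acad. Sci. Paris 337 (2003) 249--252.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989) 511--547.
\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola, Well-posedness of the transport equation by stochastic perturbation, Invent. Math. 180 (2010) 1--53.
\bibitem{FMN} F. Flandoli, M. Maurelli, M. Neklyudov, Noise prevents infinite stretching of the passive field in a stochastic vector advection equation, J. Math. Fluid Mech. 16 (2014) 805--822.
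\bibitem{FO} F. Flandoli, C. Olivera, Well-posedness of the vector advection equations by stochastic perturbation, arXiv:1609.06658.
\bibitem{Fri} K. O. Friedrichs, Symmetric hyperbolic linear differential equations, Comm. Pure Appl. Math. 7 (1954) 345--392.
\bibitem{LZ} D. Luo, G. Zhao, Strong solvability and its failure for critical SDEs, arXiv:2610.41128.
\bibitem{Mau} M. Maurelli, Wiener chaos and uniqueness for stochastic transport equation, C. R. Math. Acad. Sci. Paris 349 (2011) 669--672.
\bibitem{MNP} S.-E. A. Mohammed, T. K. Nilssen, F. N. Proske, Sobolev differentiable stochastic flows for SDEs with singular coefficients: applications to the transport equation, Ann. Probab. 43 (2015) 1535--1576.
\bibitem{Pan} E. Yu. Panov, On symmetric systems of transport equations, arXiv:2608.19835.
\bibitem{Pil} C.-A. Pillet, Some results on the quantum dynamics of a particle in a Markovian potential, Comm. Math. Phys. 102 (1985) 237--254.
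\bibitem{Sim} B. Simon, Trace Ideals and Their Applications, 2nd ed., Amer. Math. Soc., 2005.
\bibitem{Tha} B. Thaller, The Dirac Equation, Springer, 1992.
\bibitem{WLW} J. Wei, G. Lv, W. Wang, Stochastic transport equation with bounded and Dini continuous drift, arXiv preprint, May 2021.
\end{thebibliography}
\end{document}
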